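\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.4in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\vol}{vol}

\title{Local Degrees and Atypicality in Smooth Projective Families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
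\maketitle

\begin{abstract}
We study the atypical points of an arbitrary smooth projective family over a curve defined over a number field, measuring atypicality by motivated cycles. We prove that for each large prime $p$ all such points are rational over one finite extension of $\Q_p$, with ramification bounded independently of $p$. We deduce the finiteness predicted by the Zilber-Pink conjecture whenever enough successive Galois conjugates of the family are independent. For simple monodromy it suffices that the field of moduli have one place of large residue degree. The family need not be of Shimura type, and we assume no degeneration, no ordinary reduction, and no bound on heights or degrees.

Under hypotheses of the same kind we obtain de Jong's conjecture on Lefschetz pencils, and an open image theorem for algebraic points of unbounded degree.
\end{abstract}

\tableofcontents

\section{Introduction}

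Fix integers $m\geq 2$ and $d\geq\max\{5,m+2\}$, and let $\mathcal{M}$ be the coarse moduli space, over $\Q$, of smooth hypersurfaces of degree $d$ in $\mathbb{P}^{m+1}$. The Zilber-Pink conjecture predicts that only finitely many members of a Lefschetz pencil of such hypersurfaces carry unexpected algebraic cycles. For divisors on surfaces this is a conjecture of de Jong \cite[Conj.~3]{BKU2}. We confirm the prediction under a condition on the field of definition.

\begin{thm}\label{pencils}
There is a constant $r(m,d)$ with the following property. Let $(X_t)$ be a Lefschetz pencil over $\Qb$, and suppose that the field of definition of the curve it traces in $\mathcal{M}$ has a finite place of residue degree at least $r(m,d)$. Then for all but finitely many $t\in\mathbb{P}^1(\C)$, every algebraic class on every power of $X_t$ has finite orbit under monodromy. In particular, if $m=2$ then all but finitely many $X_t$ have Picard number one.
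\end{thm}

The hypothesis holds, for instance, if the degree of the field has a prime factor which is at least $r(m,d)$. For each $p$ it holds on a $p$-adically open and dense set of pencils (\S\ref{pencilsec}).

Theorem \ref{pencils} follows from results valid for all families. Let $K\subset\Qb\subset\C$ be a number field, $S$ a smooth geometrically connected curve over $K$, and $f:X\to S$ a smooth projective morphism. Fix $w\geq0$ and put $\mathbb{V}=R^wf_*\Q$. The algebraic monodromy group $\mathbf{H}$ of $\mathbb{V}$ is the identity component of the Zariski closure of the monodromy. It is semisimple \cite{Del}, and its Lie algebras form a variation of Hodge structure $\fh\subset\End(\mathbb{V})$ of weight zero. We write $n=\dim\mathbf{H}$.

For $s\in S(\C)$ let $\mathbf{M}_s\subset\mathrm{GL}(\mathbb{V}_s)$ be Andr\'e's motivic Galois group \cite{And}. This is the reductive group defined by the motivated cycles, which include all algebraic cycles. By the theorem of the fixed part, the $\mathbf{H}$-invariant tensors come from the cohomology of compactified fibre powers of $X$ over a finite cover of $S$, and so form submotives. Hence $\mathbf{M}_s$ normalizes $\fh_s$. Let $\fm_s$ be the image of $\operatorname{Lie}\mathbf{M}_s$ in $\operatorname{Der}(\fh_s)=\fh_s$.

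\begin{defn}
The point $s$ is \emph{exceptional} if $\fm_s\neq\fh_s$. It is \emph{atypical} if
\[ \dim\ \fh_{s,\C}/(\fm_{s,\C}+F^0\fh_{s,\C})\geq 2 . \]
\end{defn}

The left side is the codimension, in the flag variety of $\mathbf{H}$, of the orbit of the Hodge flag under $\mathbf{M}_s$. Suppose $\mathbf{H}$ is the derived generic Mumford-Tate group. Then the Zilber-Pink conjecture of \cite{BKU1} predicts that there are finitely many atypical points, and for $S$ it is equivalent to this statement if Hodge classes are motivated. Exceptional points are algebraic, since they form a countable set stable under $\Aut(\C/K)$.

Our central result needs no hypothesis on the family.

\begin{thm}\label{localthm}
There is an integer $e$ such that, for every sufficiently large prime $p$ and every embedding $\Qb\hookrightarrow\Qb_p$, all atypical points of $S$ are rational over a single finite extension of $\Q_p$ of ramification index at most $e$.
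\end{thm}

To obtain finiteness we compare $S$ with its conjugates $\tau S$, for $\tau\in\Gal(\Qb/\Q)$, each carrying the conjugate family.

\begin{defn}
Two curves $S,S'$ carrying families as above are \emph{independent} if, for every smooth connected complex curve with non-constant maps to $S$ and $S'$, the algebraic monodromy group of the sum of the pullbacks of $\fh$ and $\fh'$ has dimension $\dim\mathbf{H}+\dim\mathbf{H}'$. They are \emph{isogenous} if on some such curve the pullbacks of $\fh_\C$ and $\fh'_\C$ are isomorphic local systems of Lie algebras.
\end{defn}

\begin{thm}\label{mainthm}
Suppose there is $\tau\in\Gal(\Qb/\Q)$ such that $S$ is independent of $\tau^jS$ for $1\leq j<n$. Then $S$ has finitely many atypical points.
\end{thm}

By the Riemann-Hilbert correspondence both notions are preserved by conjugation. Isogeny is an equivalence relation, so the $\tau$ with $\tau S$ isogenous to $S$ form an open subgroup. Its fixed field $K_0\subset K$ is the \emph{field of moduli} of the family.

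\begin{cor}\label{simplecor}
Suppose that the Lie algebra $\fh_{s,\C}$ is simple and that $K_0$ has a finite place of residue degree at least $n$. Then $S$ has finitely many atypical points. If moreover $F^2\fh\neq0$, then $S$ has finitely many exceptional points.
\end{cor}

The condition $F^2\fh\neq 0$ says that $\fh$ is not of Shimura type. Our arguments also apply to Galois representations directly, without any appeal to the Tate conjecture or to semisimplicity.

\begin{thm}\label{openthm}
Suppose that $\fh_{s,\C}$ is simple and $F^2\fh$ has rank at least two. Let $p$ be a sufficiently large prime such that every place of $K_0$ above $p$ has residue degree at least $n$. Then for all but finitely many $s\in S(\Qb)$ the image of $\Gal(\Qb/K(s))$ in $\Aut(\fh_s\otimes\Q_p)$ is open.
\end{thm}

We do not prove the full Zilber-Pink conjecture for curves. A family defined over $\Q$ is covered by Theorem \ref{localthm} but not by the finiteness theorems; the remark ending \S\ref{conjsec} explains the obstruction. We also say nothing about Hodge classes which are not known to be motivated.

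\subsection{Strategy and Previous Work}

\subsubsection{The Pila-Zannier Strategy}

Our starting point is Urbanik's paper \cite{Urb}. Using $G$-functions, he bounds the height of a fibre with a CM summand polynomially in its degree, for families with a suitable degeneration. To deduce finiteness by point counting one must also bound the heights of the exceptional tensors. This is Step (2) in \cite[\S1.1.1]{Urb}. For abelian varieties it comes from the Masser-W\"ustholz estimates, and its absence in higher weight is what confines the finiteness theorems of \cite{Urb} to the Shimura case. We avoid this step by using no heights at all.

\subsubsection{A Local Method}

At a large prime $p$, an atypical point is a point where the $p$-adic period map meets a Frobenius-stable subvariety $Z$ of codimension at least two in a flag variety. The variety $Z$ varies with the point, but in a bounded family. We exploit this in three ways.

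In \S\ref{ramsec} we bound ramification. Codimension two gives many polynomials of degree $L$ in the periods which vanish to order about $L^2$ at the point. If the point is very ramified, its conjugates force these functions to grow quickly near the boundary of the residue disc. The Frobenius structure only allows average growth linear in $L$.

In \S\ref{degsec} we show that finitely many residue discs occur. Otherwise $Z$ deforms, together with its intersection point, over a perfect power series ring. Frobenius contracts this deformation, which forces the family of varieties $Z$ to be algebraic. A dimension count then gives a contradiction.

In \S\ref{conjsec} we use the semilinearity of Frobenius, which places the Hodge flags of $s,\tau s,\dots,\tau^{n-1}s$ on the same $Z$. By compactness, infinitely many atypical points would give an analytic curve of such configurations. The Ax-Schanuel theorem forbids this.

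Several of these ideas have antecedents. Treating ramified and unramified points separately follows the work of Coleman \cite{Col} and Buium \cite{Bui} on the Manin-Mumford conjecture, and Proposition \ref{ramprop} is an analogue of Coleman's theorem on ramified torsion points. Its proof is modelled on the principle in value distribution theory that a Zariski dense curve rarely meets a subvariety of codimension two \cite{NWY}. Deducing algebraic structure from a contraction recalls Chai's rigidity theorem \cite{Cha}. The use of semilinearity over a field of large local degree, and of the Hodge weights of global characters in \S\ref{opensec}, comes from Lawrence and Venkatesh \cite{LV}. Dogra \cite{Dog1} applied the Ax-Schanuel theorem of \cite{BCFN} to $p$-adic unlikely intersections.

\subsection{Additional Related Work}

For general variations, atypical loci of positive dimension are treated in \cite{BKU1}, and varieties not defined over $\Qb$ by Klingler and Tayou \cite{KT}. Theorem \ref{mainthm} is an arithmetic counterpart of the latter result for curves. Cadoret and Tamagawa \cite{CT} prove that finitely many points \emph{of bounded degree} on a curve have non-open Galois image. Maulik and Poonen \cite{MP} prove that the locus where the Picard number jumps is $p$-adically nowhere dense, and Baldi, Binyamini and Urbanik \cite{BBU} that algebraic Hodge generic points are dense.

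In the Shimura setting there has been rapid recent progress, including the cases of curves in $Y(1)^3$ \cite{Pap} and in $\mathcal{A}_2$ \cite{OA1}. A result for all mixed Shimura varieties has been announced \cite{OA2}; we have not examined it and do not use it. For $p$-adic approaches in commutative algebraic groups see \cite{Dog2,DP}.

\subsection{Notational Conventions}

\begin{itemize}
\item[-] We keep the notation $f,S,K,\fh,n$, and assume $n>0$, as otherwise no point is exceptional.
\item[-] A prime is \emph{large} if it exceeds a bound depending only on $f$ and $w$.
\item[-] Given $p$, we fix an arbitrary embedding $\Qb\subset\Qb_p\subset\C_p$. We normalize $|p|=p^{-1}$, and logarithms of real numbers have base $p$.
\item[-] We put $W=W(\Fb)$ and $k=W[1/p]$, and write $\sigma$ for the Witt vector Frobenius.
\end{itemize}

\section{Cohomological Preliminaries}

\subsection{Flag Subvarieties}

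Let $\fg$ be the split $\Q$-form of $\fh_{s,\C}$, and put $G=\Aut(\fg)^\circ$. A basis of $\fg$ makes $G$ a closed subgroup of $\mathrm{SL}_n$, of dimension $n$. The Hodge decomposition is a grading of the Lie algebra $\fh_{s,\C}$. We may therefore identify the Hodge filtration with a filtration $F_0$ of $\fg$ split by a rational cocharacter of $G$.

Let $\check{D}$ be the $\Aut(\fg)$-orbit of $F_0$. It is a finite union of flag varieties of $G$ of equal dimension. If $M\subset G$ has Lie algebra $\fm$, the $M$-orbit of $F\in\check D$ has codimension
\[ c(M,F)=\dim\ \fg/(\fm+F^0). \]
Call $M$ \emph{admissible} if it is connected reductive or parabolic. For parabolic $M$, let $Z(M)$ be the set of $F$ with $c(M,F)\geq2$. For reductive $M$, let $Z(M)$ be the set of $F$ which satisfy $c(M,F)\geq2$ and are split by a cocharacter of $M$. This construction commutes with $\Aut(\fg)$ and with field automorphisms. Put
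\[ \widetilde Z(M)=\{g\in G: g^{-1}F_0\in Z(M)\}. \]

\begin{lem}\label{finlem}
The set $Z(M)$ is closed, of codimension at least two in $\check D$, and is a $G$-translate of one of finitely many subvarieties defined over $\Qb$. Thus $\widetilde Z(M)$ is a right translate of one of finitely many subvarieties of $G$ of dimension at most $n-2$.
\end{lem}

\begin{proof}
For parabolic $M$ this follows from the Bruhat decomposition. Let $M$ be reductive. Its derived group $M'$ lies in one of finitely many conjugacy classes \cite{Ric}, so we may fix it. Choose maximal tori $T_1$ of $M'$ and $T_2$ of the centralizer of $M'$. After conjugating we may assume that $T_2$ contains the connected centre of $M$. Every cocharacter of $M$ is then $M'$-conjugate to one of $T_1T_2$. Only finitely many of the latter split a filtration in $\check D$, since their weights on $\fg$ are prescribed. Finally, if $F$ is split by a cocharacter of $M$, its stabilizer in $M$ is parabolic, so $MF=M'F$ is closed. Hence $Z(M)$ is a union of closed $M'$-orbits taken from a fixed finite list.
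\end{proof}

\subsection{Charts}

Theorems \ref{localthm}, \ref{mainthm} and \ref{openthm} may be checked after removing finitely many points from $S$, passing to a finite cover, and enlarging $K$. We thus assume that $K/\Q$ is Galois, that the Zariski closure of the monodromy is connected, and that $f$ extends to a semistable family over the smooth completion $\overline S$. We call the points of $\overline S\setminus S$ \emph{cusps}.

The logarithmic de Rham cohomology $\mathcal H$ is the canonical extension of $\mathbb{V}$ to $\overline S$ \cite{Ste}. Let $\mathcal G\subset\End(\mathcal H)$ be the canonical extension of $\fh$. As $\mathbf H$ is reductive, $\mathcal G$ is the annihilator of the global horizontal tensors of $\mathcal H$. Each geometric fibre of $\mathcal G$, with its Hodge filtration, is isomorphic to $(\fg,F_0)$. At a cusp this holds because $\check D$ is complete.

After enlarging $K$ we can therefore cover $\overline S$ by finitely many \'etale \emph{charts} $U\to\overline S$, affine and geometrically connected, each equipped with:
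\begin{itemize}
\item[-] an isomorphism of filtered Lie algebras $\mathcal G|_U\simeq(\fg,F_0)\otimes\mathcal O_U$;
\item[-] an \'etale coordinate $x$, such that the preimage $U^\circ$ of $S$ is either $U$ or the complement of a unique zero of $x$.
\end{itemize}
With $\partial=d/dx$, horizontal sections satisfy $\partial y=By$, where $B\in\fg\otimes\mathcal O(U^\circ)$ acts by the adjoint representation. At a cusp, $B$ has at most a simple pole, with nilpotent residue. Extend $\partial$ to a derivation $\nabla$ of $\mathcal O(U^\circ\times G)$ by $\nabla g=Bg$. It commutes with right translations.

\begin{lem}\label{denselem}
Let $Y$ be a $G$-valued formal solution of $\partial Y=BY$, possibly with logarithms, over a field $k'\supset K$. Then $P(\cdot,Y)\neq0$ for every non-zero $P\in\mathcal O(U^\circ\times G)\otimes_K k'$.
\end{lem}

\begin{proof}
The connection is regular singular with Zariski dense monodromy, so its differential Galois group is $G$. Hence the ring has no non-zero proper $\nabla$-stable ideal, and this persists under extension of constants. The kernel of evaluation at $Y$ is a proper $\nabla$-stable ideal.
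\end{proof}

\subsection{Frobenius Structures}

Let $p$ be large. Then $p$ is unramified in $K$, the semistable family and the covering by charts extend over $W$, and $\mathcal G$ extends to a direct summand of $\End(\mathcal H)$. Each residue disc of $\overline S$ is identified with a residue disc of some chart. Its \emph{centre} is the point $a\in U(W)$ for which $x(a)$ is a Teichm\"uller representative, and its coordinate is $z=x-x(a)$.

Let $N$ be the residue of $B$ at $a$, so that $N=0$ unless $a$ is a cusp. Let $\ell$ be a variable with $\partial\ell=1/z$. There is a unique solution
\[ Y(z,\ell)=Y_0(z)\exp(\ell N),\qquad Y_0\in G(k[[z]]),\quad Y_0(0)=1, \]
and $Y_0$ converges for $|z|<1$. We need the following standard facts.

\begin{prop}\label{frobprop}
There is an integer $\nu$ such that the following hold for all large $p$.
\begin{itemize}
\item[(i)] Let $\widehat{\mathcal O}$ be the $p$-adic completion of $\mathcal O(U_W)$ or $\mathcal O(U^\circ_W)$. Let $\Phi$ be a $\sigma$-linear lift of Frobenius to $\widehat{\mathcal O}$, with $\Phi(x)=x^p$ if a cusp is present. There is $A\in\Aut(\fg)(\widehat{\mathcal O}[1/p])$ such that $p^\nu A^{\pm1}$ have entries in $\widehat{\mathcal O}$, and $y\mapsto A\Phi(y)$ preserves horizontal sections. The value $A_0=A(a)$ is the same for all $\Phi$ compatible with the point $a$, and is defined over a finite extension of $\Q_p$.
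\item[(ii)] Let $s\in S(\Qb)$ lie in the disc, with coordinate $z_s$. The local Galois representation $\fh_{s,p}=\fh_s\otimes\Q_p$ is semistable. There is an isomorphism of Lie algebras $D_{\mathrm{st}}(\fh_{s,p})\otimes k\simeq\fg_k$ under which Frobenius is $\varphi=A_0\sigma$, the monodromy operator is a non-zero multiple of $N$, and the Hodge filtration is $Y(z_s,\lambda)^{-1}F_0$ for some $\lambda\in\C_p$.
\end{itemize}
\end{prop}

\begin{proof}
The bundle $\mathcal H$ computes relative logarithmic crystalline cohomology. Its Frobenius is integral and divides $p^\nu$, with $\nu$ depending only on the relative dimension \cite[\S2]{HK}. Frobenius acts bijectively on the global horizontal tensors, so it preserves $\mathcal G$. This gives (i).

For (ii) we use the semistable comparison theorem \cite{Tsu}, \cite[\S9]{CK}. The second reference allows the local equations $t_1\cdots t_j=z_s$ which occur near a cusp. By base change, the Hyodo-Kato cohomology of $X_s$ is the fibre of the crystal at $a$. The isomorphism of \cite{BO} and \cite[\S5]{HK} with de Rham cohomology is horizontal transport, which is given by $Y$ and a choice of logarithm. These isomorphisms are functorial, so they respect the invariant tensors and their annihilator.
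\end{proof}

Taking $\Phi(z)=z^p$ in (i), and comparing solutions at $z=\ell=0$, gives
\begin{equation}\label{frobeq}
A(z)\,Y^\sigma(z^p,p\ell)=Y(z,\ell)\,A_0 .
\end{equation}

\begin{defn}
A point $s\in S(\Qb)$ is \emph{$p$-atypical} if an open subgroup of its local Galois group acts on $\fh_{s,p}$ through a connected reductive or parabolic $\Q_p$-subgroup $M_p\subset\Aut(\fh_{s,p})^\circ$, whose Lie algebra $\fm_p$ satisfies
\[ \dim\ D_{\mathrm{dR}}(\fh_{s,p})/(D_{\mathrm{dR}}(\fm_p)+F^0)\geq2 . \]
\end{defn}

\begin{lem}\label{transferlem}
Every atypical point is $p$-atypical. If $s$ is $p$-atypical and $p$ is large, there is an admissible $M\subset G$, defined over a finite unramified extension of $\Q_p$, such that
\begin{equation}\label{atypeq}
\varphi(\fm)=\fm,\qquad Y(z_s,\lambda)\in\widetilde Z(M)\quad\text{for all }\lambda\in\C_p .
\end{equation}
\end{lem}

\begin{proof}
An open subgroup of the Galois group acts through $\mathbf M_s(\Q_p)$, and we take $M_p$ to be the image of $\mathbf M_s^\circ$. The subspace $\fm_s$ is the image of a motivated projector. The comparison isomorphisms respect algebraic cycles and cup products, and hence motivated cycles. So $D_{\mathrm{dR}}(\fm_p)$ is the de Rham realization of $\fm_s$, which proves the first claim.

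For the second, put $\fm=D_{\mathrm{st}}(\fm_p)\otimes k$. It is stable under $\varphi$ and $N$, and it is the Lie algebra of an inner form $M$ of $M_p$. As $D_{\mathrm{dR}}$ is a filtered fibre functor on representations of $M_p$, the Hodge filtration is split by a cocharacter of $M$. It therefore lies in $Z(M)$. Since $\exp(\lambda N)$ normalizes $M$, it preserves $Z(M)$, and (\ref{atypeq}) follows for all $\lambda$.
\end{proof}

\section{Bounding Ramification}\label{ramsec}

\begin{prop}\label{ramprop}
There is a constant $e_0$ such that $[k(z_s):k]\leq e_0$ for every large $p$ and every $p$-atypical point $s$.
\end{prop}

It suffices to treat one chart $U$. The constants in this section do not depend on $p$, on the residue disc, or on $s$.

\subsection{Auxiliary Functions}

Choose an effective divisor $\Delta$ on the completion of $U^\circ$, supported outside $U^\circ$, and put $b=\deg\Delta$ and $\Lambda_j=H^0(j\Delta)$. Taking $\Delta$ large, we may assume that $B$ has entries in $\Lambda_1$, that $\partial\Lambda_j\subset\Lambda_{j+1}$, and that $\dim\Lambda_{2j}\leq3\dim\Lambda_j$ for $j\geq1$.

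Let $V_L\subset\Q[G]$ be the image of the polynomials of degree at most $L$ in the matrix entries. It is stable under translations, and $\dim V_L\asymp L^n$. Fix a basis $(Q_i)$ of the lattice in $V_L$ given by the integer polynomials. Note that
\[ \nabla(\Lambda_j\otimes V_L)\subset\Lambda_{j+1}\otimes V_L . \]

\begin{lem}\label{auxlem}
There is $\varepsilon>0$ with the following property. Let $T=\lfloor\varepsilon L^2\rfloor\geq1$ and $\mathcal V=(\Lambda_T\otimes V_L)\otimes_Kk$. For every admissible $M$ over $k$, the subspace
\[ \mathcal V_M=\{P\in\mathcal V:\ \nabla^jP\text{ vanishes on }U^\circ\times\widetilde Z(M)\text{ for }0\leq j<T\} \]
has dimension at least $\frac12\dim\mathcal V$.
\end{lem}

\begin{proof}
By Lemma \ref{finlem}, the restriction of $V_L$ to $\widetilde Z(M)$ has dimension $O(L^{n-2})$, uniformly in $M$. So the codimension of $\mathcal V_M$ is at most
\[ T\cdot\dim\Lambda_{2T}\cdot O(L^{n-2})=O(T/L^2)\cdot\dim\mathcal V.\qedhere \]
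\end{proof}

Put $C_0=4\nu+n$. We now fix $L$ so large that
\begin{equation}\label{Lchoice}
T/8\geq C_0L+1 .
\end{equation}
Let $P_1,\dots,P_r$ be the basis of $\mathcal V$ formed from a $K$-basis of $\Lambda_T$ and the $Q_i$.

\subsection{Volumes of Norms}

Fix a residue disc. For $\rho>0$ and $h=\sum h_{ij}z^i\ell^j$, polynomial in $\ell$ and analytic on the disc apart from a pole at $z=0$, put
\[ |h|_\rho=\max_{i,j}|h_{ij}|\,p^{-i\rho} . \]
This norm is multiplicative, so it extends to quotients, and $|\partial h|_\rho\leq p^\rho|h|_\rho$.

For $P\in\mathcal V$ put $h_P=P(z,Y(z,\ell))$. By Lemma \ref{denselem}, $P\mapsto|h_P|_\rho$ is a norm on $\mathcal V$. We define a second norm by expanding the right translate of $P$ by $Y$:
\[ P(\cdot,gY)=\sum_i c_i(z,\ell)\,P_i(\cdot,g),\qquad\|P\|_\rho=\max_i|c_i|_\rho . \]

\begin{lem}\label{wronlem}
There is $C_1$ such that $\bigl|\log|h_P|_\rho-\log\|P\|_\rho\bigr|\leq C_1\rho$ for all large $p$, all $\rho>0$ and all non-zero $P\in\mathcal V$.
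\end{lem}

\begin{proof}
Let $\Omega$ be the matrix over $\mathcal O(U^\circ)$ with entries $(\nabla^jP_i)(\cdot,1)$, for $0\leq j<r$ and $1\leq i\leq r$. As $\nabla$ commutes with right translation,
\begin{equation}\label{wroneq}
(\partial^jh_P)_{0\leq j<r}=\Omega\cdot(c_i)_{1\leq i\leq r} .
\end{equation}
The functions $h_{P_i}$ are linearly independent, so their Wronskian is non-zero. Hence $\det\Omega\neq0$.

The non-zero entries of $\Omega^{\pm1}$ form a finite set of rational functions which does not depend on $p$. For large $p$, each such function $h$ is a unit at the generic point of the special fibre. Then $\log|h|_\rho$ tends to $0$ with $\rho$, and is piecewise linear with slopes bounded by the degree of $h$. So all entries of $\Omega^{\pm1}$ have norm at most $p^{C\rho}$, for a constant $C$. Now (\ref{wroneq}) gives the claim with $C_1=C+r$.
\end{proof}

Any two ultrametric norms on a finite-dimensional $k$-vector space have a common orthogonal basis \cite[\S1]{BT}. Given a reference basis, the \emph{volume} of a norm is
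\[ \vol\|\cdot\|=\sum_i\log\|e_i\|-\log|\det(e_i)|, \]
for any orthogonal basis $(e_i)$. If the logarithms of two norms differ by at most $C$, their volumes differ by at most $C$ times the dimension.

\begin{lem}\label{vollem}
On $\mathcal V$ we have $\vol\|\cdot\|_{\rho/p}-\vol\|\cdot\|_\rho\leq C_0Lr$ for all $\rho>0$.
\end{lem}

\begin{proof}
The space $(\mathcal V,\|\cdot\|_\rho)$ is an orthogonal sum of copies of $V_L\otimes k$, normed in the same way. It suffices to treat one copy.

For $Q\in V_L\otimes k$ put $Q'(g)=Q(A_0gA_0^{-1})$, and let $Q''$ be obtained by applying $\sigma^{-1}$ to the coefficients of $Q'$. Write $Q''(gY)=\sum c_iQ_i(g)$, and put $c^\Phi=c^\sigma(z^p,p\ell)$. By (\ref{frobeq}),
\[ Q(gY)=Q'(A_0^{-1}gA\,Y^\Phi)=\sum_i c_i^\Phi\,Q_i(A_0^{-1}gA). \]
Since $A$ and $A_0$ lie in the same component of $\Aut(\fg)$, the substitution $g\mapsto A_0^{-1}gA$ preserves $G$. It and its inverse act on $V_L$ by matrices with entries in $p^{-2\nu L}W[[z]]$. Moreover $c_i$ has degree at most $nL$ in $\ell$, so
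\[ p^{-nL}|c_i|_\rho\leq|c_i^\Phi|_{\rho/p}\leq|c_i|_\rho . \]
It follows that $\log\|Q\|_{\rho/p}$ and $\log\|Q''\|_\rho$ differ by at most $(2\nu+n)L$.

Finally, $Q\mapsto Q'$ and its inverse have entries of absolute value at most $p^{2\nu L}$. Pulling back by this map thus changes volumes by at most $2\nu L\dim V_L$, while pulling back by $\sigma^{-1}$ does not change them.
\end{proof}

\subsection{Proof of \ref{ramprop}}

Let $s$ be $p$-atypical, with $M$ as in Lemma \ref{transferlem}. Put $e_s=[k(z_s):k]$ and $\rho=1/e_s$. We may assume $e_s\geq2b$, so that $z_s\neq0$. As $k(z_s)/k$ is totally ramified, $|z_s|\leq p^{-\rho}$. For non-zero $P\in\mathcal V$ put
\[ \delta(P)=\log|h_P|_{\rho/p}-\log|h_P|_\rho . \]
The only pole of $h_P$ on the disc is at $z=0$, and has order at most $bT$. Hence $\delta(P)\geq-bT\rho$ for all $P$.

Suppose $P\in\mathcal V_M$. By (\ref{atypeq}), the polynomial $(\partial^jh_P)(z_s,\ell)$ is zero for $j<T$. Since $\partial=\partial_z+z^{-1}\partial_\ell$, induction on $j$ shows that the coefficient of each power of $\ell$ in $h_P$ vanishes to order $T$ at $z_s$. These coefficients are defined over $k$, so they vanish to order $T$ at all $e_s$ conjugates of $z_s$. Their Newton polygons give
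\[ \delta(P)\geq(Te_s-bT)(\rho-\rho/p)\geq T/4 . \]

Take a basis of $\mathcal V$ orthogonal for both $|h_P|_\rho$ and $|h_P|_{\rho/p}$. The basis vectors with $\delta<T/4$ span a subspace on which $\delta<T/4$, so this subspace meets $\mathcal V_M$ trivially. By Lemma \ref{auxlem}, at least $r/2$ basis vectors have $\delta\geq T/4$. The sum of $\delta$ over the basis is the difference of the volumes of the two norms. Lemmas \ref{wronlem} and \ref{vollem} therefore give
\[ rT/8-rbT\rho\ \leq\ r\,(C_0L+2C_1\rho). \]
By (\ref{Lchoice}) we obtain $e_s\leq bT+2C_1$. \qed

\section{Bounding Local Degrees}\label{degsec}

Let $e$ be the least common multiple of the positive integers up to $e_0$, and fix a large prime $p>e+1$. Extensions of $k$ of degree at most $e_0$ are tame. Hence every $p$-atypical point is rational over $k(\pi)$, where $\pi^e=p$. We extend $\sigma$ by $\sigma(\pi)=\pi$.

\subsection{A Rigidity Lemma}

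Let $\kappa\supset\Fb$ be an algebraically closed field, and put $k'=W(\kappa)[\pi,1/p]$. Let $\mathcal R$ be the ring of series
\[ y=\sum_{i\in\mathbb Z[1/p],\ i\geq0}a_it^i,\qquad a_i\in k', \]
such that for some $\theta\in(0,1)$ the family $|a_i|\theta^i$ tends to zero along the complements of finite sets. The norms $|y|_\theta=\max|a_i|\theta^i$ are multiplicative, so $\mathcal R$ is a domain. We let $\sigma$ act on $\mathcal R$ with $\sigma(t^i)=t^{pi}$.

If $y$ has no constant term then $|y|_\theta\to0$ as $\theta\to0$. Such elements can therefore be substituted into the ring $k'\{\mathsf y_1,\dots,\mathsf y_j\}$ of power series convergent near the origin.

\begin{lem}\label{rigidlem}
Let $(D,\phi)$ be an isocrystal over $W(\kappa)[1/p]$, and let $u\in D\otimes\mathcal R$ be fixed by $\phi\otimes\sigma$. Let $u_0$ be its constant term, and $y=(y_i)$ the coordinates of $u-u_0$. Then the ideal
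\[ I=\{h\in k'\{\mathsf y\}:h(y)=0\} \]
is generated by polynomials.
\end{lem}

\begin{proof}
The statement does not depend on the basis of $D$. By the Dieudonn\'e-Manin theorem we may thus assume that $\sigma^j(y_i)=p^{n_i}y_i$, for some $j\geq1$ and integers $n_i$. If $y_i\neq0$ then $|\sigma^jy_i|_\theta<|y_i|_\theta$ for small $\theta$, so $n_i>0$. If $y_i=0$ we may take $n_i=1$. Give $\mathsf y_i$ the weight $n_i$.

The ideal $I$ is stable under the semilinear operator $h\mapsto h^{\sigma^j}((p^{n_i}\mathsf y_i)_i)$. Modulo any power of the maximal ideal this operator defines an isocrystal, whose slope decomposition is the decomposition by weight. So $I$ is homogeneous modulo every such power. Ideals in a Noetherian local ring are closed, so $I$ contains the homogeneous components of its elements, and is generated by them. As the weights are positive, these components are polynomials.
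\end{proof}

\subsection{Finiteness of Residue Discs}

\begin{prop}\label{discprop}
Only finitely many residue discs contain a $p$-atypical point.
\end{prop}

\begin{proof}
Suppose that infinitely many discs of some $U^\circ$ contain one. For each such point take $M$ as in Lemma \ref{transferlem}. Choose a component of $Z(M)$ containing the Hodge flag, and form the union of all components of that dimension. This is a $\varphi$-stable cycle defined over $k$. By Lemma \ref{finlem} we may assume that all these cycles have the same dimension and degree, in a fixed equivariant projective embedding of $\check D$.

The Chow forms of effective cycles on $\check D$ of this dimension and degree form, together with $0$, a closed cone $\mathcal C$ in a representation of $\Aut(\fg)$. Write $Z_v$ for the support of the cycle with Chow form $v\neq0$; it has codimension at least two. Let $\mathcal C_0\subset\mathcal C$ be the closed cone defined by $F_0\in Z_v$. Both cones are defined over $\Q$.

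\medskip\noindent\emph{Step 1: Equations over perfect rings.} We use the lift $\Phi(x)=x^p$ and its matrix $A$. Let $R$ be a perfect $\Fb$-algebra. A point $\alpha\in U^\circ(R)$ has a unique lift $[\alpha]\in U^\circ(W(R))$ with Teichm\"uller coordinate, and this lift intertwines $\Phi$ and $\sigma$. The Taylor solution at $[\alpha]$ has the form
\[ Y_{[\alpha]}(z)=\sum_{i\geq0}B_i([\alpha])\,z^i/i!, \]
where the $B_i$ have entries in $\mathcal O(U^\circ_W)$. Since $e<p-1$, it converges integrally for $z\in\pi W(R)[\pi]$.

Fix an integer $j$. An \emph{$R$-solution} is a triple $(\alpha,z,v)$, where $\alpha$ and $z$ are as above and $v\in\mathcal C(W(R))$ has a specified coordinate equal to a unit, such that
\begin{equation}\label{soleq}
A([\alpha])\,\sigma(v)=p^jv,\qquad Y_{[\alpha]}(z)\,v\in\mathcal C_0 .
\end{equation}
After clearing denominators these are equations in $W(R)[\pi]$. So solutions are functorial in $R$ and compatible with products.

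Each of our points gives an $\Fb$-solution. Indeed, let $v$ be a primitive Chow form of its cycle. Then $A_0\sigma(v)$ is a multiple of $v$. By Lang's theorem we can rescale $v$ by a unit so that the multiplier is a power $p^j$, and $|j|$ is bounded by Proposition \ref{frobprop}(i). Passing to an infinite subset, we may assume that $j$ and the unit coordinate are the same for all the points.

\medskip\noindent\emph{Step 2: A deformation.} The product of these solutions maps to a solution $(\alpha,z,v)$ over a non-principal ultrapower $\kappa$ of $\Fb$. As the discs are distinct, $x(\alpha)$ is transcendental over $\Fb$.

Let $R$ be the perfection of $\kappa[[t]]$. There is a homomorphism of $\Fb$-algebras $\iota:\kappa\to R$ which reduces to the identity at $t=0$ and sends $x(\alpha)$ to $x(\alpha)+t$. To construct it, extend $x(\alpha)$ to a transcendence basis and fix the other basis elements. This defines $\iota$ on the perfect field they generate, and Hensel's lemma extends it to $\kappa$. Applying $\iota$ gives an $R$-solution $(\alpha_t,z_t,v_t)$ which specializes to $(\alpha,z,v)$.

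Writing $t$ also for its Teichm\"uller lift, we have $W(R)[\pi]\subset\mathcal R$, compatibly with $\sigma$. Put $a=[\alpha]$ and
\[ \eta=x([\alpha_t])-x(a),\qquad\xi=\eta+z_t-z,\qquad u=Y_a(\eta)^{-1}v_t . \]
The elements $\eta$ and $\xi$ have no constant term, and $u$ has constant term $v$. Also $\xi\neq0$, since it reduces to $t$ modulo $\pi$. The horizontality of Frobenius and the transitivity of parallel transport give
\[ A([\alpha_t])\,\sigma(Y_a(\eta))=Y_a(\eta)A(a),\qquad Y_a(z+\xi)=Y_{[\alpha_t]}(z_t)\,Y_a(\eta). \]
Hence (\ref{soleq}) becomes
\begin{equation}\label{ueq}
A(a)\,\sigma(u)=p^ju,\qquad Y_a(z+\xi)\,u\in\mathcal C_0 .
\end{equation}

\medskip\noindent\emph{Step 3: A dimension count.} Let $\Theta\subset\mathcal C$ be the Zariski closure of $u$ over $k'$, and put $q=\dim\Theta$. Apply Lemma \ref{rigidlem} with $\phi=p^{-j}A(a)\sigma$. It shows that $k'\{\mathsf y\}/I$ is the analytic local ring of $\Theta$ at $v$, and so has dimension $q$.

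Put $\gamma(\zeta)=Y_a(z+\zeta)^{-1}F_0$. By Lemma \ref{denselem}, this germ is Zariski dense in $\check D^\circ=GF_0$. Let $\mathcal A\subset\mathcal R$ be the image of $k'\{\mathsf y,\zeta\}$ under $\mathsf y\mapsto u-v$ and $\zeta\mapsto\xi$. It is a domain containing $k'\{\mathsf y\}/I$. By (\ref{ueq}), the equations expressing $\gamma(\zeta)\in Z_{v+\mathsf y}$ hold in $\mathcal A$. They do not hold identically in $\zeta$ when $\mathsf y=0$, because $Z_v$ does not contain $\check D^\circ$. By Weierstrass preparation $\mathcal A$ is finite over $k'\{\mathsf y\}/I$, so $\dim\mathcal A=q$.

Thus $\mathcal A$ defines an irreducible analytic germ of dimension $q$, on which $\zeta$ vanishes at the origin but not identically. On a small equidimensional representative, $\zeta$ takes arbitrarily small non-zero values $\zeta_1$, and its non-empty fibres have dimension at least $q-1$. For these values the set
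\begin{equation}\label{fibreeq}
\{u'\in\Theta\setminus\{0\}:\ \gamma(\zeta_1)\in Z_{u'}\}
\end{equation}
is non-empty of dimension at least $q-1$.

On the other hand, the variety of pairs $(u',F)\in(\Theta\setminus\{0\})\times\check D^\circ$ with $F\in Z_{u'}$ has dimension at most $q+\dim\check D^\circ-2$. Over a dense Zariski open subset of $\check D^\circ$, its fibres are empty or of dimension at most $q-2$. As $\gamma$ is Zariski dense, this subset contains $\gamma(\zeta_1)$ for all small $\zeta_1\neq0$. This contradicts the lower bound for (\ref{fibreeq}).
\end{proof}

\subsection{Proof of \ref{localthm}}\label{localproof}

We prove the theorem for all $p$-atypical points. They are rational over $k(\pi)$, and $\Q_p$ has finitely many extensions of each degree. By Proposition \ref{discprop} it therefore suffices to bound their degrees over $\Q_p$ within one residue disc.

Choose $j$ such that $\sigma^j$ fixes $K$, the centre $a$, and $A_0$. Then $\varphi^j=\Pi\sigma^j$, where $\Pi\in\Aut(\fg)$ is fixed by $\sigma^j$. Let $j'$ be the number of components of the Zariski closure of the group generated by $\Pi$. If $M$ is as in Lemma \ref{transferlem}, then $\fm$ is stable under $\varphi$ and under a power of $\sigma$, hence under a power of $\Pi$. It is then stable under $\Pi^{j'}$, and so under $\sigma^{jj'}$. Thus all these $M$ are defined over one finite unramified extension $k_0$ of $\Q_p$, over which $Y$ is also defined.

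By Lemma \ref{finlem}, for a fixed large $L$ there is a non-zero $Q\in V_L\otimes k_0$ vanishing on $\widetilde Z(M)$. By Lemma \ref{denselem}, some power of $\ell$ has a non-zero coefficient in $Q(Y(z,\ell))$, and this coefficient vanishes at $z_s$. All such coefficients lie in a fixed finite-dimensional $k_0$-space of analytic functions on the closed disc $|z|\leq|\pi|$. The number of zeros is locally constant on the associated projective space, which is compact, so it is bounded. This bounds $[k_0(z_s):k_0]$. \qed

\section{Independent Conjugates}\label{conjsec}

We use the following form of the Ax-Schanuel theorem.

\begin{thm}[{\cite[Thm.~A]{BCFN}}]\label{axschan}
Consider a flat principal connection on a smooth irreducible complex variety $\mathcal B$, whose structure group $G'$ is semisimple and equal to its differential Galois group. Let $\mathcal W$ be an irreducible algebraic subvariety of the total space, and $\mathcal Z$ an irreducible analytic subvariety of the intersection of $\mathcal W$ with a horizontal leaf. If $\dim\mathcal W<\dim\mathcal Z+\dim G'$, then the projection of $\mathcal Z$ lies in a proper algebraic subvariety of $\mathcal B$.
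\end{thm}

\begin{prop}\label{finprop}
Let $p$ be large, and let $\tau\in\Gal(\Qb_p/\Q_p)$ lift Frobenius. If $S$ is independent of $\tau^jS$ for $1\leq j<n$, then $S$ has finitely many $p$-atypical points.
\end{prop}

\begin{proof}
Suppose there are infinitely many. By \S\ref{degsec} and compactness, one residue disc contains a sequence of them whose coordinates $z_i$ are distinct and converge in the disc. Let $M_i$ be the groups given by Lemma \ref{transferlem}.

For $0\leq j<n$ write $\varphi^j=A_j\sigma^j$ and $Y^{(j)}=Y^{\sigma^j}$. Then $Y^{(j)}$ is a fundamental solution of the conjugate connection on $\tau^jU$. Since $\varphi^j$ preserves the Lie algebra of $M_i$, we have $A_jZ(\sigma^jM_i)=Z(M_i)$. Applying $\tau^j$ to (\ref{atypeq}) gives
\begin{equation}\label{conjeq}
A_j\,Y^{(j)}(\tau^jz_i,\lambda)^{-1}F_0\in Z(M_i)\qquad\text{for all }i,j,\lambda .
\end{equation}
Let $\Xi\subset G^n$ be the Zariski closure of the set of $(g_j)$ for which all $n$ flags $A_jg_j^{-1}F_0$ lie on a common $Z(M)$. By Lemma \ref{finlem} the varieties $Z(M)$ form finitely many families of dimension at most $n$, so
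\[ \dim\Xi\leq n+n(n-2)=n^2-n . \]

Consider the points $(\zeta_j)$ of the open unit polydisc over $\C_p$ such that $(Y^{(j)}(\zeta_j,\lambda_j))_j\in\Xi$ for all $(\lambda_j)$. They form a closed analytic set. By (\ref{conjeq}) it contains the convergent sequence $(\tau^jz_i)_j$. One of its irreducible components contains infinitely many terms, and every coordinate is non-constant on that component. So it contains a formal arc $(\zeta_j(\epsilon))_j$ with all $\zeta_j(0)\neq0$ and all $\zeta_j(\epsilon)$ non-constant.

Let $\mathcal B\subset\prod_j\tau^jU^\circ$ be the Zariski closure of this arc. It is irreducible and dominates each factor. Taking for $\lambda_j$ the formal logarithm of $\zeta_j(\epsilon)/\zeta_j(0)$, we obtain a horizontal lift of the arc which lies in $\mathcal B\times\Xi$.

This is a statement about formal power series, so we may transport it along an isomorphism $\C_p\simeq\C$ over $\Qb$. The lifted arc then lies in an irreducible analytic germ of the intersection of $\mathcal B\times\Xi$ with a horizontal leaf. This germ has positive dimension, and its projection is Zariski dense in $\mathcal B$. But
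\[ \dim(\mathcal B\times\Xi)\leq n^2<1+\dim G^n . \]
By Theorem \ref{axschan}, the algebraic monodromy group over the smooth locus of $\mathcal B$ is a proper subgroup of $G^n$.

A subalgebra of a product of semisimple Lie algebras which surjects onto every pair of factors is the whole product (Goursat's lemma and induction). So for some $i<j$ the monodromy of the $i$th and $j$th factors is not Zariski dense in $G\times G$. A dominant map of smooth varieties has image of finite index on fundamental groups. Hence the image of $\mathcal B$ in $\tau^iU^\circ\times\tau^jU^\circ$ is a curve, and it shows that $\tau^iS$ and $\tau^jS$ are not independent. Conjugating by $\tau^{-i}$ contradicts the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
The conjugates $\tau^jS$ depend only on the image of $\tau$ in $\Gal(K/\Q)$. By Chebotarev's theorem this image is induced by Frobenius, for some large $p$ and some embedding $\Qb\subset\Qb_p$. Now apply Lemma \ref{transferlem} and Proposition \ref{finprop}.
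\end{proof}

\begin{rem}
Proposition \ref{finprop} is false without a hypothesis on the conjugates. If a supersingular elliptic curve over $\mathbb F_{p^2}$ has Frobenius $\pm p$, all its lifts to $W(\mathbb F_{p^2})$ have abelian $p$-adic Galois image. So a curve in $Y(1)^2$ over $\Q$ can have infinitely many $p$-atypical points above one pair of supersingular curves. To treat curves over $\Q$ one would have to find a prime without such discs, or use global information.
\end{rem}

\section{Applications}

\subsection{Simple Monodromy}

Assume from now on that $\fg_\C$ is simple. For $F\in\check D$, a splitting gives a grading $\fg=\bigoplus\fg^i$ with $F^j=\bigoplus_{i\geq j}\fg^i$. By Griffiths transversality $B$ takes values in $F_0^{-1}$. As the differential Galois group is $G$, the parabolic subalgebra generated by $F_0^{-1}$ is all of $\fg$. Therefore $\fg^{-1}$ generates $\fg^{<0}$, and by symmetry $\fg^1$ generates $\fg^{>0}$.

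\begin{lem}\label{lielem}
Let $M\subsetneq G$ and $F\in\check D$. Then $c(M,F)\geq2$ in each of the following cases:
\begin{itemize}
\item[(i)] $M$ is connected reductive, $F$ is split by a cocharacter of $M$, and $F^2\neq0$;
\item[(ii)] $M$ is parabolic, $\sum_i i\dim\operatorname{gr}_F^i\fm\geq0$, and $\dim F^2\geq2$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\fq$ be the Killing orthogonal of the Lie algebra of a proper reductive subgroup. Then $\fq+[\fq,\fq]$ is a non-zero ideal, so it equals $\fg$.

In case (i) take $\fq=\fm^\perp$. It is graded, and $c(M,F)=\dim\fq^{<0}=\dim\fq^{>0}$. If this number is at most one, then $\fq+[\fq,\fq]$ has at most one positive weight. But $\fg$ has both the weights $1$ and $2$.

In case (ii) choose a maximal torus of $M$ which stabilizes $F$, and a splitting through this torus. Let $\Psi$ be the set of roots in the unipotent radical of $M$. Then $c(M,F)$ is the number of roots in $\Psi$ of positive weight, and the hypothesis says that the weights of $\Psi$ have non-negative sum. Suppose $c(M,F)\leq1$. A root in $\Psi$ of weight at least two would be a sum of two roots of positive weight, one of them in $\Psi$, which is impossible. So $\Psi$ contains at most one root of weight $1$, at most one of weight $-1$, and otherwise only roots of weight zero. Let $\fq$ be the orthogonal of the Levi subalgebra, so that its roots are $\Psi\cup-\Psi$. Then $\dim\fq^1\leq2$, and $F^2=[\fq^1,\fq^1]$ has dimension at most one. This is a contradiction.
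\end{proof}

\begin{proof}[Proof of Corollary \ref{simplecor}]
Let $\tau$ be a Frobenius element above the given place of $K_0$. For $1\leq j<n$ the element $\tau^j$ does not fix $K_0$ pointwise, so $\tau^jS$ is not isogenous to $S$. As $\fg_\C$ is simple, a proper subalgebra of $\fg_\C\times\fg_\C$ surjecting onto both factors is the graph of an isomorphism. So conjugates which are not isogenous are independent, and Theorem \ref{mainthm} applies. If $F^2\fh\neq0$, every exceptional point is atypical by Lemma \ref{lielem}(i).
\end{proof}

\subsection{Galois Images}\label{opensec}

We now prove Theorem \ref{openthm}. By the argument just given, Proposition \ref{finprop} applies to every embedding $\Qb\hookrightarrow\Qb_p$. These have finitely many restrictions to $K$, and each algebraic point has finitely many conjugates. So only finitely many points are $p$-atypical for some embedding. We show that every $s$ with non-open image is among them.

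Choose a finite extension $K'/K(s)$ over which the Zariski closure $G_s$ of the Galois image is connected. A Zariski dense compact subgroup of a simple $p$-adic group is open, since its Lie algebra is a non-zero ideal. Hence $G_s$ is a proper subgroup of $\Aut(\fh_{s,p})^\circ$. If it is reductive, $s$ is $p$-atypical by Lemma \ref{lielem}(i).

Otherwise, by the Borel-Tits theorem, $G_s$ lies in a proper parabolic $\Q_p$-subgroup $M_p$. The Galois character $\chi=\det\fm_p$ is de Rham and pure of weight zero. The same holds for $\det\operatorname{Ind}_{K'}^{\Q}\chi$. A de Rham character of $\Gal(\Qb/\Q)$ is a power of the cyclotomic character up to finite order, so this determinant has finite order. Consequently the integers
\[ \sum_i i\dim\operatorname{gr}^i_FD_{\mathrm{dR}}(\fm_p), \]
one for each embedding $K'\hookrightarrow\Qb_p$, have sum zero. One of them is non-negative, and for that embedding $s$ is $p$-atypical by Lemma \ref{lielem}(ii). \qed

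\subsection{Lefschetz Pencils}\label{pencilsec}

It remains to prove Theorem \ref{pencils}. Take $w=m$. The monodromy of the universal family of hypersurfaces has finite index in the orthogonal or symplectic group of the primitive lattice \cite{Bea}. By Zariski's theorem, the smooth locus $S$ of any Lefschetz pencil has the same monodromy. Let $\fh_{\mathbb R}$ be the corresponding real Lie algebra, which is absolutely simple and non-compact. The image $\Gamma\subset\Aut(\fh_{\mathbb R})$ of the monodromy is a lattice. Our assumption on $(m,d)$ gives $F^2\fh\neq0$, because $h^{2,0}\geq2$ if $m=2$, while $h^{m,0}$ and $h^{m-1,1}$ are non-zero if $m\geq3$.

\begin{lem}\label{isoglem}
There is $\beta=\beta(m,d)$ such that the Lefschetz pencils isogenous to a given one trace at most $\beta$ curves in $\mathcal M$.
\end{lem}

\begin{proof}
Let $D\subset\check D(\C)$ be the $\Aut(\fh_{\mathbb R})$-orbit of the Hodge filtrations. After adding the points of finite local monodromy, the period map of $S$ to $\Gamma\backslash D$ is proper \cite{Gri2}. The preimage $\mathcal I_S\subset D$ of its image is thus a closed analytic curve. It is irreducible, because $\pi_1(S)$ surjects onto $\Gamma$.

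Let $\Gamma_S\supset\Gamma$ be the stabilizer of $\mathcal I_S$ in $\Aut(\fh_{\mathbb R})$. It is closed, and its Lie algebra is normalized by $\Gamma$, hence is an ideal. As $\dim D>1$ this ideal is proper, so $\Gamma_S$ is discrete. The normalizer of a lattice is also discrete, by Zariski density. By Wang's theorem \cite{Wan}, $\Gamma$ lies in only finitely many discrete subgroups, and it has finite index in each.

Suppose $S'$ is isogenous to $S$. The isomorphism of local systems is given by some $g\in\Aut(\fh_\C)$ which conjugates a finite index subgroup of $\Gamma$ into $\Gamma$. Its complex conjugate acts on this subgroup in the same way, so $g$ is real by Zariski density. The local systems are irreducible, so by the theorem of the fixed part the isomorphism has a pure Hodge type. This type is $(0,0)$, as the Hodge numbers agree. Hence $g\mathcal I_S$ and $\mathcal I_{S'}$ share an open subset, and so are equal. It follows that $g\Gamma_Sg^{-1}=\Gamma_{S'}$.

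There are boundedly many possibilities for $\Gamma_{S'}$. Each determines $g$ up to the normalizer of $\Gamma_S$, in which $\Gamma_S$ has bounded index. So there are boundedly many possibilities for $\mathcal I_{S'}$. Finally, the period map $\mathcal M(\C)\to\Gamma\backslash D$ has discrete fibres by the infinitesimal Torelli theorem \cite{Gri1}. It is definable in an o-minimal structure \cite{BKT}, so its fibres have bounded cardinality. Each $\mathcal I_{S'}$ thus comes from boundedly many curves in $\mathcal M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pencils}]
Put $r(m,d)=n\beta$, and let $\tau$ be a Frobenius element above the given place. The Lefschetz pencils $\tau^jS$, for $0\leq j<n\beta$, trace distinct curves in $\mathcal M$. If $\tau^jS$ were isogenous to $S$ for some $1\leq j<n$, then so would be $\tau^{ij}S$ for $0\leq i\leq\beta$, contradicting Lemma \ref{isoglem}. As in the proof of Corollary \ref{simplecor}, we conclude that $S$ has finitely many exceptional points.

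If $t$ is not exceptional, then $\mathbf M_t^\circ$ acts on primitive cohomology by similitudes and surjects onto the adjoint group of $\mathbf H$. Its derived group is therefore $\mathbf H$. The rest of the cohomology of $X_t$ is spanned by powers of the hyperplane class. So every algebraic class on a power of $X_t$ is fixed by $\mathbf H$, and has finite monodromy orbit. Since $\mathbf H$ fixes no non-zero primitive class, the assertion on Picard numbers follows.
\end{proof}

\begin{rem}
Sending a pencil to its curve in a projective closure of $\mathcal M$ gives a non-constant rational map, over $\Q$, from a Grassmannian to a Chow variety. Let $\psi$ be a non-constant affine coordinate of this map. On a dense Zariski open set, the value of $\psi$ lies in the field of definition of the curve. The elements of $\Qb_p$ which generate an extension of residue degree at least $r(m,d)$ form a dense set, which is open by Krasner's lemma. This gives the open dense set of pencils mentioned after Theorem \ref{pencils}.
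\end{rem}

\end{document}
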